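\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Gal{Gal}
\DeclareMathOperator\Kos{Kos}
\DeclareMathOperator\rk{rk}
\DeclareMathOperator\sgn{sgn}

\def\bQ{{\mathbf{Q}}} \def\bZ{{\mathbf{Z}}}
\def\bF{{\mathbf{F}}} \def\bG{{\mathbf{G}}}
\def\cA{{\mathcal A}} \def\cD{{\mathcal D}}
\def\rR{{\mathrm R}} \def\rH{{\mathrm H}}
\def\fm{{\mathfrak m}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{Hochschild--Serre differentials for abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the pages on which the Hochschild--Serre spectral sequence of an abelian variety over a field can have a non-zero differential. With coefficients in $\bZ_\ell$ or $\bZ/\ell^n$, this happens on page $r$ if and only if $\ell-1$ divides $r-1$. We deduce, for every prime $\ell$, that the K\"unneth projectors of an abelian variety need not be $\ell$-integral over the ground field, and that divisor classes need not have $\ell$-integral divided powers, even in \'etale cohomology.
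\end{abstract}

\maketitle

\section{Introduction and statement of the results}

\subsection{The differentials}
Let $A$ be an abelian variety over a field $k$ with separable closure $k_s$, and let $\ell$ be a prime that is invertible in $k$. Let $R$ be either $\bZ/\ell^n$ with $n\geq 1$, or $\bZ_\ell$. In the latter case all cohomology is continuous. The subject of this paper is the Hochschild--Serre spectral sequence
\begin{equation}\label{eq:HS}
	E_2^{p,q} = \rH^p\big(k,\,\rH^q(A_{k_s},R)\big) \Longrightarrow \rH^{p+q}(A,R).
\end{equation}

Multiplication by an integer $m$ on $A$ acts on the $q$-th row as $m^q$. Taking for $m$ a primitive root modulo $\ell$, one finds that
\begin{equation}\label{eq:weights}
	d_r=0 \quad \text{unless} \quad r\equiv 1 \pmod{\ell-1},
\end{equation}
see \cite[Lemma 1.2]{PetrovSkorobogatov}. Which of the remaining differentials can be non-zero?

Petrov \cite[Cor.~9.5]{Petrov} gave a formula for the first candidate, the differential $d_\ell$ leaving the $\ell$-th row. Petrov and Skorobogatov \cite[Thm.~1]{PetrovSkorobogatov} then found an abelian surface over $\bQ$ for which $d_2$ is non-zero with $\bZ/2$-coefficients. They also proved that with finite coefficients (\ref{eq:HS}) degenerates for Jacobians of curves with a rational divisor class of degree one \cite[Thm.~3]{PetrovSkorobogatov}. To our knowledge no example was known with $\ell$ odd, or with $r>2$. We show that (\ref{eq:weights}) is the only restriction on the page.

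\begin{theorem}\label{thm:pages}
Let $\ell$ be a prime, let $R$ be $\bZ/\ell^n$ or $\bZ_\ell$, and let $r\geq 2$. The following are equivalent:
\begin{enumerate}
\item there is an abelian variety over a field of characteristic different from $\ell$ for which the differential $d_r$ of (\ref{eq:HS}) is non-zero;
\item $\ell-1$ divides $r-1$.
\end{enumerate}
In (1) the abelian variety can be taken principally polarized, and the field can be taken of any given characteristic different from $\ell$. If $R$ is finite then the field can be taken finitely generated.
\end{theorem}

In particular, there is no page at which (\ref{eq:HS}) degenerates for all abelian varieties, and for $\ell=2$ every page occurs.

The examples are totally degenerate abelian varieties over iterated Laurent series fields. In sections \ref{sec:lattices} and \ref{sec:degenerate} we show that their spectral sequences contain, as direct summands, the spectral sequences of certain explicit filtered Koszul complexes. Those are studied in section \ref{sec:koszul}. An identity involving the Artin--Schreier map $\alpha\mapsto\alpha^\ell-\alpha$ allows us to lengthen a differential by $\ell-1$, and we iterate it.

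\begin{remark}
A non-zero $d_r$ requires a field of $\ell$-cohomological dimension at least $r$. By (\ref{eq:weights}) there are therefore no examples over number fields if $\ell$ is odd.
\end{remark}

\begin{remark}
The spectral sequence (\ref{eq:HS}) is that of the semidirect product of the Tate module with the Galois group. For abstract semidirect products with abelian kernel, the differentials have been studied since Charlap and Vasquez \cite{CharlapVasquez}, and non-zero ones were found for instance by Totaro \cite{Totaro} and by Langer and L\"uck \cite{LangerLueck}. Examples with a finite quotient do not directly give examples over fields, since cohomology classes of a finite group may die in Galois cohomology. We use free abelian quotients instead. Our construction needs coefficients in a field larger than $\bF_\ell$, in order to tell a representation from its Frobenius twist. This device also appears in \cite{Petrov}.
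\end{remark}

\subsection{Splittings and K\"unneth projectors}

We say that $\rR\Gamma(A_{k_s},R)$ \emph{splits} if it is isomorphic to $\bigoplus_q \rH^q(A_{k_s},R)[-q]$ in the derived category of Galois modules. This implies that (\ref{eq:HS}) degenerates at $E_2$. Taelman \cite[Prop.~1]{Taelman} showed that the cochain complex of a lattice of rank $d$ splits equivariantly once $d!$ is inverted. Applied to the Tate module, his argument gives a splitting for $\ell>2\dim A$. A bound that is linear in the dimension is in fact unavoidable.

\begin{theorem}\label{thm:dimension}
Let $\ell$ be a prime and $g$ a positive integer.
\begin{enumerate}
\item If $\ell$ is odd and $g<\ell$, then $\rR\Gamma(A_{k_s},\bZ_\ell)$ splits for every principally polarized abelian variety $A$ of dimension $g$ over a field $k$ in which $\ell$ is invertible.
\item If $g\geq 4\ell$, then in every characteristic different from $\ell$ there is a principally polarized abelian variety $A$ of dimension $g$ over a finitely generated field $k$ with $d_\ell\neq 0$ for $R=\bZ/\ell$. Neither $\rR\Gamma(A_{k_s},\bZ/\ell)$ nor $\rR\Gamma(A_{k_s},\bZ_\ell)$ splits.
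\end{enumerate}
\end{theorem}

The first part is an integral instance of Deligne's criterion \cite{Deligne}, and is included for comparison. The second part implies that for the universal abelian variety $\pi$ over $\cA_g$, the complex $\rR\pi_\ast\bZ_\ell$ does not split if $g\geq 4\ell$.

\begin{corollary}\label{cor:kunneth}
Let $A$ be as in Theorem \ref{thm:dimension} (2).
\begin{enumerate}
\item Some K\"unneth projector in $\rH^{2g}((A\times A)_{k_s},\bZ/\ell(g))$ does not come from $\rH^{2g}(A\times A,\bZ/\ell(g))$. In particular $A$ has no Chow--K\"unneth decomposition with $\bZ_{(\ell)}$-coefficients, even in \'etale Chow groups.
\item Let $x$ be the first Chern class of the Poincar\'e bundle on $A\times A^\vee$. Then for some $i$ the class $x^i$ is not divisible by $i!$ in $\rH^{2i}(A\times A^\vee,\bZ_\ell(i))$.
\end{enumerate}
\end{corollary}

Kahn has shown that over a separably closed field, and away from the characteristic, the Deninger--Murre projectors lift to integral \'etale Chow groups and $i$-th powers are divisible by $i!$ \cite[Prop.~1.1, Thm.~1.7]{Kahn}. Over a general base he obtains such results after inverting the primes up to a bound that is at most $2g$ \cite[Thm.~1.10]{Kahn}. Esnault \cite[Rem.~4.1]{Esnault} had found a divisor class on an abelian surface whose square is not divisible by $2$. Corollary \ref{cor:kunneth} shows that every prime up to $g/4$ has to be inverted.

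\begin{remark}
Engel, de Gaay Fortman and Schreieder \cite{EGFS}, and Engel and Schreieder \cite{EngelSchreieder}, also use totally degenerate families, to show that divided powers of a theta divisor on a very general complex abelian variety need not be algebraic. By Kahn's results their obstructions disappear in \'etale Chow groups. Ours persist there, but they depend on the ground field.
\end{remark}

\begin{remark}
We do not determine the optimal bound in Theorem \ref{thm:dimension}, nor the largest possible order of $d_r$. See \cite[Lemma 1.2]{PetrovSkorobogatov} for an upper bound on the latter.
\end{remark}

\section{A filtered Koszul complex}\label{sec:koszul}

By a \emph{lattice} we mean a free abelian group of finite rank. Let $X$ be a lattice with basis $g_1,\ldots,g_a$ and let $V$ be a complex of $X$-modules. We write $\Kos(X,V)$ for the total complex of the Koszul complex of the operators $g_i-1$ on $V$, with exterior degrees $0,\ldots,a$. It computes $\rR\Gamma(X,V)$. All filtrations will be finite and decreasing.

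Let $\bF$ be a field of characteristic $\ell$ and $\chi\colon X\to\bF$ an additive map. We denote by $J(\chi)$ the ring $\bF[w]/(w^2)$, filtered by the powers of $(w)$, on which $x\in X$ acts as multiplication by $1+\chi(x)w$. A tensor product of such modules carries the product filtration, and its Koszul complex inherits a filtration from it.

\begin{proposition}\label{prop:koszul}
Let $m\geq 1$. Put $r=1+m(\ell-1)$, $N=1+2m(\ell-1)$ and $X=\bZ^{m+1}$. There are a finite field $\bF$ of characteristic $\ell$ and additive maps $\chi_1,\ldots,\chi_N\colon X\to\bF$ such that the spectral sequence of the filtered complex
\[
	\Kos\big(X,\,J(\chi_1)\otimes\cdots\otimes J(\chi_N)\big)
\]
has $d_r\neq 0$. If $m=1$ then one can take $\bF$ of order $\ell^2$.
\end{proposition}

The proof rests on an identity for the truncated exponential
\[
	\exp_\ell(z)=\sum_{i=0}^{\ell-1} \frac{z^i}{i!}.
\]

\begin{lemma}\label{lemma:identity}
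Let $w_1,\ldots,w_\ell$ be elements of square zero in a commutative $\bF$-algebra. Put $s=w_1+\cdots+w_\ell$ and $u=w_1\cdots w_\ell$. Then for all $\alpha\in\bF$ we have
\[
	\exp_\ell\big({-\alpha(s+u)}\big)\,\prod_{i=1}^{\ell}(1+\alpha w_i)=1+(\alpha^\ell-\alpha)\,u.
\]
\end{lemma}

\begin{proof}
We have $s^\ell=su=u^2=0$. For $i<\ell$ the $i$-th elementary symmetric function of $w_1,\ldots,w_\ell$ equals $s^i/i!$. Hence
\[
	\prod_{i=1}^{\ell}(1+\alpha w_i)=\exp_\ell(\alpha s)+\alpha^\ell u,
	\qquad
	\exp_\ell\big({-\alpha(s+u)}\big)=\exp_\ell(-\alpha s)-\alpha u.
\]
Since $s^\ell=0$ we have $\exp_\ell(\alpha s)\exp_\ell(-\alpha s)=1$, and the identity follows by multiplying out.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:koszul}]
We first choose the characters. Write $\wp(\alpha)=\alpha^\ell-\alpha$. Choose $a_1,\ldots,a_{m+1}$ in a finite field $\bF$ of characteristic $\ell$ such that
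\[
	a_1=1,\qquad \wp(a_{i+1})=a_i\quad(1\leq i<m),\qquad \lambda:=\wp^m(a_{m+1})\neq 0.
\]
For $m=1$ we can take $a_2\in\bF_{\ell^2}\setminus\bF_\ell$. Let $g_1,\ldots,g_{m+1}$ be the standard basis of $X$. Define additive maps $\psi_1,\ldots,\psi_{m+1}\colon X\to\bF$ by $\psi_1(g_i)=a_i$ and $\psi_{j+1}=\wp\circ\psi_j$. Then
\begin{equation}\label{eq:triangular}
	\psi_j(g_i)=0\quad(i<j),\qquad \psi_j(g_j)=1\quad(j\leq m),\qquad \psi_{m+1}(g_{m+1})=\lambda.
\end{equation}

As tensor factors we take one copy of $J(\psi_1)$, with variable $w_0$, and for each $j=1,\ldots,m$ we take $2(\ell-1)$ copies of $J(\psi_j)$, with variables $w_{j,i}$ and $n_{j,i}$ for $1\leq i\leq\ell-1$. Their tensor product $M$ is the polynomial ring on these $N$ variables modulo their squares. Let
\[
	P\subset M
\]
be the subring generated by $w_0$ and the $w_{j,i}$. It has $r$ variables, so its maximal ideal $\fm_P$ satisfies $\fm_P^{r+1}=0$. Every element of $\fm_P$ has $\ell$-th power zero.

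Put $c_j=n_{j,1}+\cdots+n_{j,\ell-1}$. The product of $m$ symmetric groups on $\ell-1$ letters acts on $M$ by permuting the $n_{j,i}$ for each fixed $j$, and its ring of invariants is
\[
	S=P[c_1,\ldots,c_m]/(c_1^\ell,\ldots,c_m^\ell).
\]
An element $x\in X$ acts on $M$ as multiplication by
\[
	T(x)=\big(1+\psi_1(x)w_0\big)\prod_{j=1}^m\Big(\exp_\ell\big(\psi_j(x)c_j\big)\prod_{i=1}^{\ell-1}\big(1+\psi_j(x)w_{j,i}\big)\Big)\in S.
\]
The group has order prime to $\ell$, so averaging makes $S$ a filtered direct summand of the $X$-module $M$. It thus suffices to treat $\Kos(X,S)$. This is the Koszul complex of the elements
\[
	t_i=T(g_i)-1\qquad(1\leq i\leq m+1),
\]
filtered by the powers of the maximal ideal $\fm$ of $S$.

Next we compute $t_{m+1}$ modulo $t_1,\ldots,t_m$. Define elements of $\fm_P$ by $u_0=w_0$ and
\[
	s_j=u_{j-1}+\sum_{i=1}^{\ell-1}w_{j,i},\qquad u_j=u_{j-1}\prod_{i=1}^{\ell-1}w_{j,i}\qquad(1\leq j\leq m).
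\]
So $u_m$ is the product of all the variables of $P$. It is non-zero, lies in $\fm_P^r$, and is killed by $\fm_P$. Let
\[
	\rho\colon S\to P,\qquad c_j\mapsto-(s_j+u_j),
\]
be the indicated homomorphism of $P$-algebras. We claim that $\rho$ maps the product of the factors of $T(x)$ with index at most $j$ (including the factor $1+\psi_1(x)w_0$) to $1+\psi_{j+1}(x)u_j$. This holds for $j=0$. The step from $j-1$ to $j$ is Lemma \ref{lemma:identity}, applied to $u_{j-1},w_{j,1},\ldots,w_{j,\ell-1}$ and $\alpha=\psi_j(x)$. Taking $j=m$ and using (\ref{eq:triangular}) we find
\begin{equation}\label{eq:rho}
	\rho(t_1)=\cdots=\rho(t_m)=0,\qquad\rho(t_{m+1})=\lambda u_m.
\end{equation}

Modulo $\fm^2$ and the variables of $P$ we have $t_i\equiv\sum_{j\leq m}\psi_j(g_i)c_j$. By (\ref{eq:triangular}) the elements $t_1,\ldots,t_m$ together with the variables of $P$ therefore span $\fm/\fm^2$, and $P\to S/(t_1,\ldots,t_m)$ is surjective. Its composition with $\rho$ is the identity, so $\ker\rho=(t_1,\ldots,t_m)$. Hence there are $b_1,\ldots,b_m\in S$ with
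\[
	b_1t_1+\cdots+b_mt_m+t_{m+1}=\lambda u_m.
\]

Up to signs, the last differential of $\Kos(X,S)$ is the map
\[
	D\colon S^{m+1}\to S,\qquad(z_i)\mapsto\textstyle\sum_i z_it_i.
\]
The element $z=(b_1,\ldots,b_m,1)$ lies in filtration $0$, and $Dz=\lambda u_m$ lies in filtration $r$. So $z$ defines a class on the $r$-th page, and $d_r$ maps it to the class of $\lambda u_m$. If the latter were zero, we would have
\[
	u_m\in\fm\cdot(t_1,\ldots,t_{m+1})+\fm^{r+1}.
\]
By (\ref{eq:rho}), the map $\rho$ sends the right-hand side into $\fm_Pu_m+\fm_P^{r+1}=0$. But $\rho(u_m)=u_m\neq 0$. We conclude that $d_r\neq 0$.
\end{proof}

\section{Unipotent actions on lattices}\label{sec:lattices}

Let $X$, $Y$ and $B$ be lattices and let $\beta\colon X\times B\to Y$ be a bilinear map. The group $B$ acts on $\Lambda=X\oplus Y$ by
\[
	b\cdot(x,y)=(x,\,y+\beta(x,b)).
\]
We consider the Lyndon--Hochschild--Serre spectral sequence
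\begin{equation}\label{eq:LHS}
	E_2^{p,q}=\rH^p\big(B,\,\rH^q(\Lambda,R)\big)\Longrightarrow\rH^{p+q}(\Lambda\rtimes B,\,R).
\end{equation}
If $K$ is any bounded below complex of $B$-modules representing $\rR\Gamma(\Lambda,R)$, then from $E_2$ on, (\ref{eq:LHS}) is the spectral sequence of $\Kos(B,K)$, filtered by exterior degree.

\subsection{Coefficients in a finite field}

\begin{proposition}\label{prop:summand}
Let $\bF$ be a field of order $\ell^d$, let $X$ be a lattice, and let $\chi_1,\ldots,\chi_N\colon X\to\bF$ be additive maps. There are lattices $Y$ and $B$ of rank $dN$ and a bilinear map $\beta\colon X\times B\to Y$ with the following property. From $E_2$ on, the spectral sequence of
\[
	\Kos\big(X,\,J(\chi_1)\otimes\cdots\otimes J(\chi_N)\big)[-N]
\]
is a direct summand of (\ref{eq:LHS}) with $R=\bF$.
\end{proposition}

\begin{proof}
Take $B=Y=(\bZ^d)^N$ and identify their reductions modulo $\ell$ with $\bF^N$. Let $\beta$ be any bilinear map lifting
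\[
	X\times\bF^N\to\bF^N,\qquad\big(x,(b_i)_i\big)\mapsto(\chi_i(x)b_i)_i.
\]
Let $I$ be the set of pairs $\alpha=(i,\sigma)$ with $1\leq i\leq N$ and $\sigma\in\Gal(\bF/\bF_\ell)$. For such a pair let $\eta_\alpha\colon Y\to\bF$ and $\varphi_\alpha\colon B\to\bF$ be the $i$-th coordinate followed by $\sigma$, and put $\psi_\alpha=\sigma\circ\chi_i$. By linear independence of characters, the $\eta_\alpha$ form an $\bF$-basis of $\Hom(Y,\bF)$ and the $\varphi_\alpha$ form one of $\Hom(B,\bF)$. Moreover
\begin{equation}\label{eq:beta}
	\eta_\alpha(\beta(x,b))=\psi_\alpha(x)\,\varphi_\alpha(b).
\end{equation}

The group $G=\Lambda\rtimes B$ consists of triples $(x,y,b)$ with product
\[
	(x,y,b)(x',y',b')=(x+x',\;y+y'+\beta(x',b),\;b+b').
\]
Its subgroup $Y$ is central, with quotient $X\times B$. We begin by finding a small model for $\rR\Gamma(Y,\bF)$ in $\cD^+(\bF[X\times B])$.

By (\ref{eq:beta}) there is a representation $V_\alpha$ of $G$, with basis $v_0,v_1,v_2$, in which $(x,y,b)$ acts by
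\[
	v_0\mapsto v_0,\qquad v_1\mapsto v_1+\varphi_\alpha(b)v_0,\qquad v_2\mapsto v_2+\psi_\alpha(x)v_1+\eta_\alpha(y)v_0.
\]
Let $U_\alpha=\langle v_0,v_1\rangle$ and $W_\alpha=V_\alpha/\langle v_0\rangle$, and write $f_1,f_2$ for the images of $v_1,v_2$ in $W_\alpha$. The natural map gives a complex of $X\times B$-modules
\[
	C_\alpha=[\,U_\alpha\to W_\alpha\,]
\]
in degrees $0$ and $1$. It is a subcomplex of $[V_\alpha\to W_\alpha]$, which is a resolution of the trivial $G$-module $\bF$. So we have a morphism $C_\alpha\to\bF$ in $\cD^+(\bF[G])$. Restricted to $Y$, the complex $C_\alpha$ is $\bF\oplus\bF[-1]$, and this morphism has components $1$ and $\pm\eta_\alpha\in\Ext^1_{\bF[Y]}(\bF,\bF)$.

Let $C=\bigotimes_{\alpha\in I}C_\alpha$. The tensor product of these morphisms is adjoint to a morphism
\[
	C\to\rR\Gamma(Y,\bF)
\]
in $\cD^+(\bF[X\times B])$. Up to signs, it sends the natural basis of the cohomology of $C$ to the cup products of distinct $\eta_\alpha$. As $\rH^\bullet(Y,\bF)$ is the exterior algebra on the $\eta_\alpha$, it is an isomorphism. It follows that $\Kos(X,C)$ represents $\rR\Gamma(\Lambda,\bF)$. Hence (\ref{eq:LHS}) is the spectral sequence of
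\[
	\Kos(B,\Kos(X,C))\cong\Kos(X,\Kos(B,C)),
\]
filtered by the exterior degree for $B$.

We now simplify $\Kos(B,C)$. Let $\varepsilon_\alpha$ be the endomorphism of $C_\alpha$ that sends $v_1$ to $v_0$ and kills $v_0$ and $W_\alpha$. It commutes with the differential and with $X$. This makes $C$ a complex of modules over the local ring
\[
	O=\bF[\varepsilon_\alpha\colon\alpha\in I]/(\varepsilon_\alpha^2\colon\alpha\in I),
\]
and $b\in B$ acts through the element $\prod_\alpha(1+\varphi_\alpha(b)\varepsilon_\alpha)$ of $O$. Since the $\varphi_\alpha$ form a basis of $\Hom(B,\bF)$, the images of the elements $b-1$, for $b$ in a basis of $B$, form a minimal system of generators of the maximal ideal of $O$. This system differs from $(\varepsilon_\alpha)_\alpha$ by an invertible matrix over $O$, so the two have isomorphic Koszul complexes. We obtain an isomorphism of filtered complexes of $X$-modules
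\[
	\Kos(B,C)\cong\bigotimes_{\alpha\in I}L_\alpha,
\]
where $L_\alpha=C_\alpha\oplus\xi C_\alpha$ is the Koszul complex of $\varepsilon_\alpha$ on $C_\alpha$. Here $\xi$ has degree $1$ and filtration $1$.

The differential of $L_\alpha$ sends $v_1$ to $f_1+\xi v_0$ and $\xi v_1$ to $-\xi f_1$, and kills the other six basis vectors. So as a filtered complex of $X$-modules,
\[
	L_\alpha=\langle v_0\rangle\oplus\langle v_1,f_1,f_2,\xi v_0\rangle\oplus\langle\xi v_1,\xi f_1,\xi f_2\rangle.
\]
The first summand is $\bF$. The second maps to $J(\psi_\alpha)[-1]$ by
\[
	v_1\mapsto 0,\qquad f_2\mapsto 1,\qquad f_1\mapsto w,\qquad\xi v_0\mapsto-w.
\]
This is a filtered map of complexes of $X$-modules, and a quasi-isomorphism on both graded pieces. Select the second summand for the pairs $\alpha=(i,\mathrm{id})$ and the first summand for all other pairs. We get a direct summand of $\Kos(B,C)$ with a filtered quasi-isomorphism to $\big(\bigotimes_iJ(\chi_i)\big)[-N]$. Applying $\Kos(X,-)$ finishes the proof.
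\end{proof}

\subsection{Other coefficients}

\begin{proposition}\label{prop:lattice}
Let $r\geq 2$ with $r\equiv 1\pmod{\ell-1}$, and let $R$ be $\bZ/\ell^n$ or $\bZ_\ell$. Then there are $X$, $Y$, $B$ and $\beta$ such that (\ref{eq:LHS}) has $d_r\neq 0$. If $r=\ell$ and $R=\bZ/\ell$ then one can take $\Lambda$ of rank $4\ell$.
\end{proposition}

\begin{proof}
The spectral sequence with coefficients in $\bF$ arises from the one with coefficients in $\bZ/\ell$ by extension of scalars. So for $R=\bZ/\ell$ it suffices to combine Propositions \ref{prop:koszul} and \ref{prop:summand}. If $r=\ell$ then $m=1$, $d=2$ and $N=2\ell-1$, and $\Lambda$ has rank $2+2(2\ell-1)=4\ell$.

For general $R$, start with data for which $d_r\neq 0$ modulo $\ell$. Let $K$ be the complex of $\bZ$-valued cochains on $\Lambda$, and put $\Phi=\Kos(B,K)$. The graded pieces and the $E_1$-page of $\Phi$ are torsion-free, and $\Phi\otimes R$ gives rise to (\ref{eq:LHS}).

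Let $Q_n$ be the complex $\ell^n\colon\bZ\to\bZ$ in degrees $0$ and $1$, filtered by degree. For every filtered complex $\Psi$ whose graded pieces and $E_1$-page are torsion-free, the projection $Q_n\to(\bZ/\ell^n)[-1]$ induces, up to a shift of indices, isomorphisms
\begin{equation}\label{eq:mod}
	E_i(\Psi\otimes Q_n)\cong E_i(\Psi/\ell^n)\qquad(i\geq 2)
\end{equation}
compatible with the differentials. Indeed, on $E_1$ it gives the quasi-isomorphism from $E_1(\Psi)\otimes Q_n$ to $E_1(\Psi)/\ell^n[-1]$.

Now replace $\beta$ by its direct sum with the map $\bZ\times\bZ\to\bZ$, $(x,b)\mapsto\ell xb$. This adds a summand $\bZ^2$ to $\Lambda$ and a summand $\bZ$ to $B$. The cohomology modules of $\rR\Gamma(\bZ^2,\bZ)$ are free over $\bZ$, hence of projective dimension at most one over the group ring of $\bZ$. So this complex is the sum of its cohomology modules. The generator of $\bZ$ acts on $\rH^1(\bZ^2,\bZ)$ by an elementary matrix with off-diagonal entry $\pm\ell$, so $\Kos(\bZ,\rH^1(\bZ^2,\bZ))$ has $Q_1$ as a direct summand. By the K\"unneth formula, the spectral sequence of $\Phi\otimes Q_1\otimes R$ is, up to a shift, a direct summand of (\ref{eq:LHS}) for the new data. It remains to show that it has $d_r\neq 0$.

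By (\ref{eq:mod}), the spectral sequence of $\Phi\otimes Q_1$ agrees with that of $\Phi/\ell$ from $E_2$ on. It has $d_r\neq 0$ and is unchanged by tensoring with $\bZ_\ell$. This settles $R=\bZ_\ell$. For $R=\bZ/\ell^n$, apply (\ref{eq:mod}) to $\Psi=\Phi\otimes Q_1$. It identifies the spectral sequence in question with that of $\Phi\otimes Q_1\otimes Q_n$. The Koszul complex $Q_1\otimes Q_n$ of $(\ell,\ell^n)$ is isomorphic to that of $(\ell,0)$, and so has $Q_1$ as a direct summand. Hence again $d_r\neq 0$.
\end{proof}

\section{Totally degenerate abelian varieties}\label{sec:degenerate}

We use the following form of non-archimedean uniformization, see \cite{Mumford} and \cite[Ch.~6]{FresnelVanDerPut}. Let $L$ be a field, complete for a discrete valuation $v$. Let $M$ be a lattice and let $q\colon M\times M\to L^\times$ be a symmetric bimultiplicative map such that $v\circ q$ is positive definite. Embed $M$ in the torus $\Hom(M,\bG_m)$ by $q$. Then the rigid analytic quotient is a principally polarized abelian variety $A$ over $L$, of dimension $\rk M$, and there is a Galois-equivariant isomorphism
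\begin{equation}\label{eq:uniformization}
	A(\bar L)\cong\Hom(M,\bar L^\times)/M.
\end{equation}

\begin{proposition}\label{prop:realization}
Let $\beta\colon X\times B\to Y$ be a bilinear map of lattices, and let $k_0$ be an algebraically closed field in which $\ell$ is invertible. There are an extension $k$ of $k_0$ and a principally polarized abelian variety $A$ over $k$, of dimension $\rk\Lambda$, such that (\ref{eq:LHS}) is a direct summand of (\ref{eq:HS}), for $R=\bZ/\ell^n$ and for $R=\bZ_\ell$.
\end{proposition}

\begin{proof}
Put $M=X\oplus Y^\vee$. For $b\in B$ define a symmetric bilinear form on $M$ by
\[
	\nu_b\big((x,\eta),(x',\eta')\big)=\eta'(\beta(x,b))+\eta(\beta(x',b)).
\]
Let $B$ act on $\Lambda'=M\oplus M^\vee$ by
\begin{equation}\label{eq:monodromy}
	b\cdot(\mu,f)=\big(\mu,\,f+\nu_b(\mu,-)\big).
\end{equation}
Since $M^\vee=X^\vee\oplus Y$, we have a decomposition of $B$-modules
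\[
	\Lambda'=(X\oplus Y)\oplus(Y^\vee\oplus X^\vee),
\]
whose first summand is $\Lambda$. So (\ref{eq:LHS}) is a direct summand of the spectral sequence of $\Lambda'\rtimes B$. We will realize the latter by an abelian variety. The forms $\nu_b$ need not be positive, and we use an auxiliary variable to make up for this.

Choose a basis $b_1,\ldots,b_h$ of $B$ and a positive definite symmetric form $\nu_0\colon M\times M\to\bZ$. Let
\[
	L=k_0(\!(t_1)\!)\cdots(\!(t_h)\!)(\!(s)\!),
	\qquad
	q(\mu,\mu')=s^{\nu_0(\mu,\mu')}\prod_{i=1}^ht_i^{\nu_{b_i}(\mu,\mu')}.
\]
The $s$-adic valuation of $q$ is $\nu_0$, so $q$ defines a principally polarized abelian variety over $L$. Fix compatible systems of $\ell$-power roots of $s$ and of the $t_i$, and a generator of $\bZ_\ell(1)$. Let $k=L(s^{1/\ell^\infty})$, and let $A$ be the base change of the abelian variety to $k$.

The Kummer characters of the $t_i$ give a homomorphism
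\[
	\kappa\colon\Gal(k_s/k)\to\bZ_\ell^h=B\otimes\bZ_\ell.
\]
The field $L$ is henselian for its natural valuation with value group $\bZ^{h+1}$ and residue field $k_0$. Considering value groups we see that $\kappa$ is surjective. The fixed field of $\ker\kappa$ is henselian, with $\ell$-divisible value group and algebraically closed residue field of characteristic different from $\ell$. By Ostrowski's lemma all its finite extensions have degree prime to $\ell$. So $\ker\kappa$ has order prime to $\ell$.

The chosen roots give compatible bimultiplicative $\ell$-power roots of $q$. By (\ref{eq:uniformization}) these identify the Tate module $T=T_\ell A$ with $\Lambda'\otimes\bZ_\ell$. The roots of $s$ and the roots of unity lie in $k$, so the Galois group acts on $T$ through $\kappa$, by the formula (\ref{eq:monodromy}).

The origin splits the fundamental exact sequence of $A$, and $\rH^\bullet(T,R)\to\rH^\bullet(A_{k_s},R)$ is an isomorphism, both sides being the exterior algebra on $\Hom(T,R)$. Hence (\ref{eq:HS}) is the spectral sequence of $T\rtimes\Gal(k_s/k)$. (See \cite[Lemma 1.7, Remark 1.8]{PetrovSkorobogatov}. The argument there is written for $\ell=2$ and applies to any $\ell$.) Consider the maps of split extensions
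\[
	\Lambda'\rtimes B\longrightarrow T\rtimes(B\otimes\bZ_\ell)\longleftarrow T\rtimes\Gal(k_s/k).
\]
Both induce isomorphisms on $E_2$. For the right one this holds because $\ker\kappa$ has order prime to $\ell$. For the left one it holds because a lattice and its $\ell$-adic completion have the same cohomology with coefficients in finite $\ell$-primary modules over the completion, and hence also in inverse limits of such modules. So the three spectral sequences are isomorphic from $E_2$ on.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pages}]
That (1) implies (2) is (\ref{eq:weights}). The converse follows from Propositions \ref{prop:lattice} and \ref{prop:realization}, with $k_0$ of the given characteristic.

Assume that $R$ is finite. The polarized abelian variety $A$ descends to a finitely generated subfield $k_1$ of $k$. The spectral sequence over $k$ is the filtered colimit of the spectral sequences over the finitely generated fields between $k_1$ and $k$. So $d_r$ is non-zero over one of these fields.
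\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dimension} (2)]
For $r=\ell$ and $R=\bZ/\ell$ the above construction gives an example of dimension $4\ell$. For larger $g$ take its product with $g-4\ell$ elliptic curves. The original example is a retract of this product, so $d_\ell$ remains non-zero. Therefore $\rR\Gamma(A_{k_s},\bZ/\ell)$ does not split. Neither does $\rR\Gamma(A_{k_s},\bZ_\ell)$, since its cohomology is torsion-free and a splitting could be reduced modulo $\ell$.
\end{proof}

\section{Splittings and K\"unneth projectors}\label{sec:splitting}

\begin{proof}[Proof of Theorem \ref{thm:dimension} (1)]
Let $T=T_\ell A$ and $H=\Hom(T,\bZ_\ell)$. The complex $\rR\Gamma(A_{k_s},\bZ_\ell)$ is represented by the complex $C^\bullet$ of continuous cochains on $T$. For $j<\ell$ we use the antisymmetrization map $a^j\colon\wedge^jH\to C^j$ from the proof of \cite[Prop.~1]{Taelman}, given by
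\[
	a^j(\varphi_1\wedge\cdots\wedge\varphi_j)=\frac{1}{j!}\sum_{\sigma\in S_j}\sgn(\sigma)\,\varphi_{\sigma 1}\cup\cdots\cup\varphi_{\sigma j}.
\]
It is Galois-equivariant and takes values in cocycles. By graded commutativity it induces the standard isomorphism $\wedge^jH\to\rH^j(C^\bullet)$. Since $g<\ell$, this takes care of the degrees $j\leq g$.

Let $\theta\in(\wedge^2H)(1)$ be the class of the polarization. As $\ell$ is odd, $a^2(\theta)$ is defined, and it is an invariant cocycle. For $j<g$ we obtain an equivariant map
\[
	(\wedge^jH)(j-g)\to C^{2g-j},\qquad v\mapsto a^2(\theta)^{g-j}\cup a^j(v),
\]
with values in cocycles. It remains to see that multiplication by $\theta^{g-j}$ is an isomorphism from $\wedge^jH$ to $\wedge^{2g-j}H$, where we now ignore twists.

Since $\theta$ is a perfect form, multiplication by $\theta$ and contraction with the dual form generate an action of $\mathfrak{sl}_2$ on $\wedge^\bullet H$ over $\bZ_\ell$. Consider the endomorphism of $\wedge^jH$ obtained by multiplying $g-j$ times and then contracting $g-j$ times. Over $\bQ_\ell$, it acts on $\theta^i$ times the primitive part of degree $j-2i$ by the scalar $\pm((g-j+i)!/i!)^2$. These scalars are units because $g-j+i\leq g<\ell$. So the endomorphism has invertible determinant, and multiplication by $\theta^{g-j}$ is an isomorphism.
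\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:kunneth}]
(1) By Poincar\'e duality and the K\"unneth formula, a class in $\rH^{2g}(A\times A,\bZ/\ell(g))$ defines an endomorphism of $\rR\Gamma(A_{k_s},\bZ/\ell)$ in the derived category of Galois modules, and hence an endomorphism of (\ref{eq:HS}). If the class lifts the $q$-th K\"unneth projector, then this endomorphism is the identity on the $q$-th row and zero on the other rows. All differentials leaving the $q$-th row then vanish. Since $d_\ell\neq 0$, this cannot happen for every $q$. The cycle classes of a Chow--K\"unneth decomposition with $\bZ_{(\ell)}$-coefficients would provide such lifts for all $q$.

(2) Suppose that $x^i=i!\,y_i$ for all $i$. Over $k_s$ the cohomology is torsion-free, so there $y_i$ becomes $x^i/i!$. Up to sign, $x$ becomes $\sum_je_j\otimes e_j^\ast$ for dual bases of $\rH^1(A_{k_s},\bZ_\ell)$ and $\rH^1(A^\vee_{k_s},\bZ_\ell(1))$. Therefore
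\[
	x^i/i!=\sum_{|J|=i}\epsilon_i\,e_J\otimes e_J^\ast,
\]
with a sign $\epsilon_i$ depending only on $i$. It follows that the composition of the correspondence $y_i$ with the transpose of $y_{2g-i}$ is a class in $\rH^{2g}(A\times A,\bZ_\ell(g))$ that acts as $\pm 1$ on $\rH^{2g-i}(A_{k_s},\bZ_\ell)$ and as zero in the other degrees. Reducing modulo $\ell$ we obtain lifts of all K\"unneth projectors, in contradiction with (1).
\end{proof}

\begin{thebibliography}{99}

\bibitem{CharlapVasquez}
L.~S. Charlap and A.~T. Vasquez, \emph{The cohomology of group extensions}, Trans. Amer. Math. Soc. \textbf{124} (1966), 24--40.

\bibitem{Deligne}
P.~Deligne, \emph{Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales}, Publ. Math. IH\'ES \textbf{35} (1968), 107--126.

\bibitem{EGFS}
P.~Engel, O.~de Gaay Fortman and S.~Schreieder, \emph{Matroids and the integral Hodge conjecture for abelian varieties}, preprint, 2025.

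\bibitem{EngelSchreieder}
P.~Engel and S.~Schreieder, \emph{On the degree of subvarieties on abelian varieties}, arXiv:2606.31894.

\bibitem{Esnault}
H.~Esnault, \emph{Some elementary theorems about divisibility of $0$-cycles on abelian varieties defined over finite fields}, Int. Math. Res. Not. (2004), no.~19, 929--935.

\bibitem{FresnelVanDerPut}
J.~Fresnel and M.~van der Put, \emph{Rigid analytic geometry and its applications}, Progress in Mathematics 218, Birkh\"auser, 2004.

\bibitem{Kahn}
B.~Kahn, \emph{Divided powers on abelian varieties}, arXiv:2602.11135, version of June 2026.

\bibitem{LangerLueck}
M.~Langer and W.~L\"uck, \emph{On the group cohomology of the semi-direct product $\bZ^n\rtimes_\rho\bZ/m$ and a conjecture of Adem--Ge--Pan--Petrosyan}, J. Pure Appl. Algebra \textbf{216} (2012), 1318--1339.

\bibitem{Mumford}
D.~Mumford, \emph{An analytic construction of degenerating abelian varieties over complete rings}, Compositio Math. \textbf{24} (1972), 239--272.

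\bibitem{Petrov}
A.~Petrov, \emph{Non-decomposability of the de Rham complex and non-semisimplicity of the Sen operator}, arXiv:2302.11389.

\bibitem{PetrovSkorobogatov}
A.~Petrov and A.~Skorobogatov, \emph{On spectral sequences for semiabelian varieties over non-closed fields}, arXiv:2411.15353.

\bibitem{Taelman}
L.~Taelman, \emph{Characteristic classes for curves of genus one}, Michigan Math. J. \textbf{64} (2015), 633--654.

\bibitem{Totaro}
B.~Totaro, \emph{Cohomology of semidirect products}, J. Algebra \textbf{182} (1996), 469--475.

\end{thebibliography}

\end{document}
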